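\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{eg}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\id}{{\rm id}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\ot}{\otimes}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\GG}{\mathbb G}
\newcommand{\WW}{\mathbb W}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\sm}{\par\smallskip\noindent}
\newenvironment{pf}{\par\noindent{\bf Proof:} }{\hfill$\Box$\par\medskip}

\begin{document}
\title{Fourier dualities and locally compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Fourier duality $(T,X,S)$ of Hopf $C^*$-algebras with a single covariant representation reduces to a locally compact quantum group and its dual. In particular, Haar weights exist for every multiplicative unitary whose legs are $C^*$-algebras and which is a multiplier of their tensor product. It follows that $S$ is dualizable and that all Fourier dualities $(T',X',S)$ have the same reduced form. Without a covariant representation, one Hopf $C^*$-algebra can have infinitely many reduced duals.
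\end{abstract}
\noindent{\small 2020 Mathematics Subject Classification: Primary 46L67; Secondary 46L55, 22D35}

\section*{0\hspace{0.25in}Introduction}

A Fourier duality, in the sense of Ng \cite{Ng}, consists of two Hopf $C^*$-algebras and a unitary bicharacter whose slices are dense in both. Multiplicative unitaries enter only through its covariant representations. The main results of \cite{Ng} concern an algebra $S$ occurring in \emph{two} Fourier dualities $(T,X,S)$ and $(S,Y,R)$, each with a covariant representation. The Fourier algebra $A_S$ is then the predual of the von Neumann algebra generated by $S$ in either representation (\cite[4.9]{Ng}). If $S$ is also dualizable, the images of $T$ and $R$ are isomorphic (\cite[4.13]{Ng}).

The closest later work concerns manageable and modular multiplicative unitaries (\cite{W1}, \cite{SW1}). For these, So{\l}tan and Woronowicz \cite{SW2} proved that the Hopf $C^*$-algebra determines the predual, the reduced dual and the bicharacter, and Roy \cite{Roy} proved that all covariant representations are faithful. Modularity essentially postulates a polar decomposition of the antipode. Even then, Haar weights have required separate arguments (see e.g. \cite{W2} and \cite{DJM}).

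Here we assume only that $(T,X,S)$ has \emph{one} covariant representation. We prove that its reduced form is given by a locally compact quantum group in the sense of Kustermans and Vaes, and that the remaining hypotheses of Ng hold automatically (Theorem \ref{main}). We also prove that an \emph{arbitrary} Fourier duality $(T',X',S)$ has the same reduced form (Theorem \ref{unique}). Example \ref{cones} shows that the one remaining hypothesis cannot be dropped.

These results rest on Theorem \ref{haar}: every well-behaved multiplicative unitary comes from a locally compact quantum group. We assume no regularity, irreducibility, modularity or separability, and we do not assume that the antipode is closable. Its closability is the main difficulty and is the subject of Section 2. There we construct compact operators whose eigenvectors are forced, together with their adjoints, to be matrices of coefficients of the unitary. Section 3 builds the Haar weights from this. Section 4 returns to Fourier dualities, and Section 5 deals with uniqueness.

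\section{Preliminaries and notation}

Square brackets denote norm closed linear spans. Representations are non-zero and non-degenerate. A vector $\xi\in H$ is also regarded as an operator $\CC\to H$, so that $\xi\eta^*$ has rank one. For $B\subseteq\cL(H)$ we put $H\ot B=[\xi\ot b:\xi\in H,\ b\in B]$, and similarly for $B\ot H$ and $H^*\ot B$. We write $\omega_{\xi,\eta}=\langle\,\cdot\,\xi,\eta\rangle$, $\omega_\xi=\omega_{\xi,\xi}$ and $\bar f(x)=\overline{f(x^*)}$. Flips are denoted by $\Sigma$ and $\sigma$, and $\cK=\cK(H)$.

\begin{defn}[\cite{Ng}]
(a) A \emph{Hopf $C^*$-algebra} is a $C^*$-algebra $S$ with a non-degenerate coassociative $*$-homomorphism $\delta_S:S\to M(S\ot S)$ such that $\delta_S(S)(1\ot S)$ and $\delta_S(S)(S\ot1)$ lie in $S\ot S$. A (left, right) \emph{Hopf ideal} is a non-zero closed $S$-invariant (left, right) ideal of the convolution algebra $S^*$. The \emph{Fourier algebra} $A_S$ is the intersection of all Hopf ideals, and $S_{irr}$ is the quotient of $S$ by the annihilator of $A_S$. We call $S$ \emph{irreducible} if every Hopf ideal separates its points.
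\sm
(b) Let $X\in M(T\ot S)$ be a unitary with $(\id\ot\delta_S)X=X_{12}X_{13}$ and $(\delta_T\ot\id)X=X_{13}X_{23}$. Put $j_T(f)=(\id\ot f)X$, $j_S(g)=(g\ot\id)X$, $S^\#=j_T^{-1}(T)$ and $T^\#=j_S^{-1}(S)$. Then $(T,X,S)$ is a \emph{Fourier duality} if $[j_T(S^\#)]=T$ and $[j_S(T^\#)]=S$. It is \emph{reduced} if $[j_T(A_S)]=T$ and $[j_S(A_T)]=S$.
\sm
(c) A pair $(\mu,\nu)$ of representations of $S$ and $T$ on $H$ is \emph{$X$-covariant} if $u_{12}X_{13}v_{23}=v_{23}u_{12}$, where $u=(\id\ot\mu)X$ and $v=(\nu\ot\id)X$.
\end{defn}

By slicing, covariance is equivalent to either one of
\begin{equation}\label{cov}
(\mu\ot\id)\delta_S(s)=v(\mu(s)\ot1)v^*,\qquad(\id\ot\nu)\delta_T(t)=u^*(1\ot\nu(t))u .
\end{equation}
The spaces $S^\#$ and $T^\#$ are Hopf ideals (\cite[3.3]{Ng}). Both $(S,X^\sigma,T)$ and $(S^{op},X^{\sigma*},T^{op})$ are Fourier dualities, where $op$ flips the comultiplication. If $(\mu,\nu)$ is $X$-covariant, then $(\nu,\mu)$ is covariant for the second of them. We refer to this as \emph{symmetry}.

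\begin{defn}[cf. \cite{Tim}]
Let $W$ be a unitary on $H\ot H$ with $W_{12}W_{13}W_{23}=W_{23}W_{12}$. For $\omega\in\cL(H)_*$ put $\lambda(\omega)=(\id\ot\omega)W$ and $\hat\lambda(\omega)=(\omega\ot\id)W$. We call $W$ \emph{well-behaved} if $S_W=[\hat\lambda(\cL(H)_*)]$ and $\hat S_W=[\lambda(\cL(H)_*)]$ are $C^*$-algebras and $W\in M(\hat S_W\ot S_W)$.
\end{defn}

Until the end of Section 3, we fix such a $W$. Write $B=S_W$, $\hat B=\hat S_W$, $M=B''$ and $\hat M=\hat B''$. As in \cite{BS}, the comultiplications are $\Delta(x)=W(x\ot1)W^*$ and $\hat\Delta(y)=W^*(1\ot y)W$. The maps $\lambda:M_*\to\hat B$ and $\hat\lambda:\hat M_*\to B$ are injective homomorphisms. Let $B_0=\hat\lambda(\hat M_*)$ and
$$w_{\eta,\xi}=(\eta^*\ot1)W(\xi\ot1),\qquad c_{\beta,\alpha}=(\beta^*\ot1)W(1\ot\alpha),\qquad C=[c_{\beta,\alpha}:\alpha,\beta\in H].$$
For $f\in M_*$, let $L_f=(f\ot\id)\Delta$ and $R_f=(\id\ot f)\Delta$. Thus
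\begin{equation}\label{LR}
(\id\ot L_f)W=(\lambda(f)\ot1)W,\qquad(\id\ot R_f)W=W(\lambda(f)\ot1).
\end{equation}
An \emph{isometric corepresentation} is an isometry $U\in\cL(H_U)\vt M$ with $(\id\ot\Delta)U=U_{12}U_{13}$. Its coefficients $u_{\eta,\xi}$ are defined like those of $W$, and it satisfies
\begin{equation}\label{absorb}
U_{13}W_{23}=U_{12}^*W_{23}U_{12}.
\end{equation}
The unitary $\hat W=\Sigma W^*\Sigma$ is again well-behaved. Passing to it replaces $B$, $\Delta$, $C$ by $\hat B$, $\sigma\hat\Delta$, $C^*$.

\begin{lem}\label{spans}
(a) $W(H\ot B)=H\ot B$, $W(\hat B\ot H)=\hat B\ot H$ and $[C\hat B]=\cK$.
\sm
(b) $[\Delta(B)(B\ot1)]=[\Delta(B)(1\ot B)]=B\ot B$, and so $[\Delta(B)(H\ot1)]=H\ot B$. The same holds for $(\hat B,\hat\Delta)$.
\sm
(c) $[\Delta(B)(C\ot1)]=[(C\ot1)\Delta(B)]=\cK\ot B$ and $[(C^*\ot1)\,\sigma\hat\Delta(\hat B)]=\cK\ot\hat B$.
\end{lem}
\begin{pf}
(a) The first two equalities hold since $W$ is a unitary multiplier of $\cK\ot B$ and of $\hat B\ot\cK$. The third follows from the second.
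\sm
(b) Apply (a) to $\Delta(w_{\eta,\xi})=(\eta^*\ot1\ot1)W_{12}W_{13}(\xi\ot1\ot1)$, multiplied by $B\ot1$ on the left or by $1\ot B$ on the right. Then take adjoints, and pass to $\hat W$.
\sm
(c) For $b\in B$ and $c=c_{\beta,\alpha}$ we have
\begin{align*}
\Delta(b)(c\ot1)&=(\beta^*\ot\Delta(b))W_{12}(1\ot\alpha\ot1)\\
&=(\id\ot\Delta)\big((\beta^*\ot b)W\big)(1\ot\alpha\ot1)W^*,\\
(c\ot1)\Delta(b)&=(\id\ot\Delta)\big((\beta^*\ot1)\Delta(b)\big)W_{12}(1\ot\alpha\ot1).
\end{align*}
By (a) and (b), the operators in the second line have closed span $(\cK\ot B)W^*=\cK\ot B$. By (b), those in the first and third lines have the same closed span. The last equality is obtained from $\hat W$.
\end{pf}

\begin{lem}\label{riesz}
Let $\iota:E\to Y$ be a bounded map of Banach spaces with dense range. Let $\Psi$ and $\Phi$ be compact operators on $E$ and $Y$ with $\iota\Psi=\Phi\iota$. Then each eigenvector of $\Phi$ with non-zero eigenvalue lies in $\iota(E)$.
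\end{lem}
\begin{pf}
The Riesz projections at that eigenvalue satisfy $\iota e_\Psi=e_\Phi\iota$. Hence $\iota e_\Psi(E)$ is dense in the finite dimensional space $e_\Phi(Y)$, and so equals it.
\end{pf}

\section{Self-adjoint coefficients}

Both $B_0$ and $B_0^*$ are dense in $B$, but it is not evident that they have a non-zero element in common. In this section we show that their intersection is large.

Let $Y=\cK\ot B$, and let $E$ be the trace class operators on $H\ot H$. Define
$$m\big((\alpha\ot\xi)(\beta\ot\eta)^*\big)=\alpha\beta^*\ot w_{\eta,\xi}.$$
Fix an orthonormal basis $(e_j)$ of $H$. For finite sums $\zeta=\sum e_k\ot\xi_k$ and $\zeta'=\sum e_l\ot\eta_l$ we have $\|m(\zeta\zeta'^*)\|^2\le\sum\|w_{\eta_l,\xi_k}\|^2\le\|\zeta\|^2\|\zeta'\|^2$. So $m$ extends to a contraction $E\to Y$ with dense range. The map
$$\iota:E\to Y,\qquad\iota(\rho)=Wm(\rho)$$
also has dense range. Its matrix entries lie in $B_0$, because $W_{13}W_{23}=(\hat\Delta\ot\id)W$ gives
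\begin{equation}\label{slice}
(\gamma'^*\ot1)\iota(\rho)(\gamma\ot1)=\hat\lambda(\omega),\qquad\omega(y)=\Tr\big((\gamma\gamma'^*\ot1)\hat\Delta(y)\rho\big).
\end{equation}

A \emph{lift} of an operator $\Phi$ on $Y$ is a bounded operator $\Psi$ on $E$ with $\iota\Psi=\Phi\iota$. Our lifts will have the form $\Psi(\rho)=(\id\ot\Tr)(Q\rho Q'^*)$, where $Q,Q':H\ot H\to H\ot H\ot H'$ and the trace is taken over an auxiliary space $H'$. Put $W'=\Sigma W$.

\begin{lem}\label{lifts}
Let $a=w_{\eta',\xi'}$, $c=c_{\beta',\alpha'}$ and $f\in M_*$. The following six types of operators on $Y$ have the indicated lifts.
$$\begin{array}{c|c|c|c}
&\Phi(k)&Q(\alpha\ot\xi)&Q'(\beta\ot\eta)\\ \hline
1&\Delta(a^*)k&a^*\alpha\ot\xi&\beta\ot\eta\\
2&(c^*\ot1)k&W'_{23}W_{12}^*(\beta'\ot\alpha\ot\xi)&W'_{23}(\beta\ot\alpha'\ot\eta)\\
3&(\id\ot R_f)k&\hat\Delta(\lambda(f))(\alpha\ot\xi)&\beta\ot\eta\\
4&W(\id\ot L_f)(W^*kW)W^*&\alpha\ot\xi&\sigma\hat\Delta(\lambda(f)^*)(\beta\ot\eta)\\
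5&k(c\ot1)&\alpha\ot\xi&c^*\beta\ot\eta\\
6&k\Delta(a)&W'_{23}(\alpha\ot\xi\ot\xi')&W'_{23}W_{31}^*(\beta\ot\eta\ot\eta')
\end{array}$$
\end{lem}
\begin{pf}
Write $m_0=\alpha\beta^*\ot w_{\eta,\xi}$. Types 1 and 5 are immediate. Types 3 and 4 follow by applying $\hat\Delta\ot\id$ to (\ref{LR}), since
$$Wm_0=\sum_je_j\beta^*\ot w_{e_j,\alpha}w_{\eta,\xi},\qquad m_0W=\sum_j\alpha e_j^*\ot w_{\eta,\xi}w_{\beta,e_j}.$$
For the other two types, note that (\ref{absorb}) with $U=W$ gives
\begin{equation}\label{prod}
\alpha\beta^*\ot w_{\eta_1,\xi_1}w_{\eta_2,\xi_2}=m\big((\id\ot\Tr)(\zeta\zeta'^*)\big),
\end{equation}
where $\zeta=W'_{23}(\alpha\ot\xi_1\ot\xi_2)$ and $\zeta'=W'_{23}(\beta\ot\eta_1\ot\eta_2)$.

The identity $W_{23}^*W_{12}W_{13}=W_{12}W_{23}^*$ yields $W^*(c\ot1)W=\sum_jc_{\beta',e_j}\ot w_{\alpha',e_j}^*$. So type 2 replaces $m_0$ by
$$\sum_j(c_{\beta',e_j}^*\alpha)\beta^*\ot w_{\alpha',e_j}w_{\eta,\xi},\quad\mbox{and}\quad\sum_jc_{\beta',e_j}^*\alpha\ot e_j=W^*(\beta'\ot\alpha).$$
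Type 6 replaces $m_0$ by
$$\sum_j\alpha(w_{\eta',e_j}^*\beta)^*\ot w_{\eta,\xi}w_{e_j,\xi'},\quad\mbox{and}\quad\sum_je_j\ot w_{\eta',e_j}^*\beta=W^*(\eta'\ot\beta).$$
In both cases (\ref{prod}) gives the stated lift.
\end{pf}

\begin{lem}\label{compact}
If $\Phi_i$ is of type $i$, then $\Phi_6\Phi_5\Phi_4\Phi_3\Phi_2\Phi_1$ has a compact lift.
\end{lem}
\begin{pf}
Composing the lifts amounts to composing the operators $Q$, and likewise the operators $Q'$, while tensoring the auxiliary spaces. Say that such an operator \emph{factors through} a space $\cal X$ of operators with values in $H\ot H$ if it is a norm limit of sums of operators $(x\ot1)D$, with $x\in\cal X$ and $D$ bounded.

We have $W^*(\beta'\ot a^*)\in H\ot B$, and $W'_{23}$ leaves the first leg alone. So after the first two steps, $Q$ factors through $H\ot1$. By Lemma \ref{spans}(b), after the third step it factors through $H\ot\hat B$. Steps 4 and 5 do not change $Q$. By Lemma \ref{spans}(c), they make $Q'$ factor through $\cK\ot\hat B$, and hence through $H\ot\hat B$.

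By Lemma \ref{spans}(a), both operators in the last row of the table carry $H\ot\hat B$ into
$$W'_{23}(H\ot\hat B\ot H)=H\ot H\ot\hat B.$$
Thus the final $Q$ and $Q'$ are norm limits of sums of operators $\zeta\ot D$ with $\zeta\in H\ot H$. A pair of operators of this form gives the rank one map $\rho\mapsto\Tr(D\rho D'^*)\zeta\zeta'^*$.
\end{pf}

\begin{prop}\label{dense}
The space ${\cal D}=\iota(E)\cap\iota(E)^*$ is dense in $Y$ and invariant under all six types.
\end{prop}
\begin{pf}
Put $\Phi^\dagger(k)=\Phi(k^*)^*$. This exchanges types 1 and 6, exchanges types 2 and 5, and preserves types 3 and 4. The invariance of $\cal D$ follows.

Let $\cal A$ be the algebra generated by the six types. Let $\cal J$ be the ideal of those $\Phi\in\cal A$ for which both $\Phi$ and $\Phi^\dagger$ have compact lifts. If $\Phi$ and $\Phi'$ are products as in Lemma \ref{compact}, then $\Phi\Phi'^\dagger\in\cal J$. The operators of any one type have no common kernel, because $\Delta$ is injective and $[BH]=[CH]=H$. Hence ${\cal J}\ne0$.

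Let $\cal R$ be the closed span of the rank one maps $k\mapsto\Omega(k)y$, with $\Omega\in\cL(H\ot H)_*$ and $y\in Y$. We have
$$b_1L_{\omega_{\xi,\eta}}(x)b_2=(\eta^*\ot b_1)W(x\ot1)W^*(\xi\ot b_2).$$
By Lemma \ref{spans}(a), the maps $x\mapsto b_1L_f(x)b_2$ on $B$ therefore have the same closed span as the maps $x\mapsto f(x)b$. Since $W\in M(Y)$, it follows that the maps $k\mapsto y_1^*\Phi_4(k)y_2$, with $y_i\in Y$ and $\Phi_4$ of type 4, have closed span $\cal R$. By Lemma \ref{spans}(c) we may take each $y_i$ of the form $\Delta(a)(c\ot1)$. So ${\cal A}\cap{\cal R}$ is dense in $\cal R$. As $[{\cal R}\Phi{\cal R}]=\cal R$ for every $\Phi\neq0$, the space ${\cal J}\cap{\cal R}$ is dense in $\cal R$ too.

Given $y\neq0$, choose $\Omega$ with $\Omega(y)=1$, and choose $\Phi_n\in{\cal J}\cap{\cal R}$ converging to the idempotent $\Omega(\cdot)y$. For large $n$, the Riesz projection $p_n$ of $\Phi_n$ for the disc of radius $1/2$ about $1$ has rank one, and $p_ny\to y$. Now $p_ny$ and $(p_ny)^*$ are eigenvectors of the compact operators $\Phi_n$ and $\Phi_n^\dagger$, with non-zero eigenvalues. By Lemma \ref{riesz}, $p_ny\in\cal D$.
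\end{pf}

\begin{thm}\label{closable}
The space $N=\{\omega\in\hat M_*:\hat\lambda(\omega)^*\in B_0\}$ is norm dense in $\hat M_*$.
\end{thm}
\begin{pf}
By (\ref{slice}) and Proposition \ref{dense}, $\hat\lambda(N)=B_0\cap B_0^*$ is dense in $B$. It is an algebra, and it is invariant under all $L_f$ and $R_f$. By (\ref{LR}), the closure of $N$ is $z\hat M_*$ for a central projection $z\in\hat M$.

Since $z\hat M_*$ is a subalgebra, $(1\ot(1-z))W(z\ot z)=0$. Hence $(1-z)\hat\lambda(N)z=0$. So $z$ commutes with $B$, and $\hat\Delta(z)=1\ot z$.

Let $\xi'\in(1-z)H$, $a=w_{\eta',\xi'}$ and $k\in\cal D$. The last row of the table shows that $k\Delta(a)=\iota(\rho)$ with $(1\ot z)\rho=0$. So the functionals in (\ref{slice}) vanish on $z\hat M$. They also belong to $N$, as $k\Delta(a)\in\cal D$. Therefore $k\Delta(a)=0$ for all $k\in\cal D$. Thus $w_{\eta',\xi'}=0$ for all $\eta'$, which forces $\xi'=0$. Hence $z=1$.
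\end{pf}

\section{Haar weights}

We now pass from Theorem \ref{closable} to invariant weights. The method of implementing the antipode by a closed operator and taking its polar decomposition comes from \cite{KV1} (see also \cite{MV}). The use of a weight of the form $\Tr(P\,\cdot)$ goes back to \cite{W2}.

By an \emph{involution} we mean a closed, densely defined antilinear operator $G$ with $G=G^{-1}$. The antiunitary in its polar decomposition has square $1$.

\begin{lem}\label{inv}
(a) $M$ has a faithful normal representation on a space $K$ with an involution $G$ such that $u_{\xi,\eta}G\subseteq Gu_{\eta,\xi}$ for all coefficients of all isometric corepresentations.
\sm
(b) $\hat M$ has a faithful normal representation on a space $\hat K$ with an involution $\hat G$ such that $\lambda(\bar f)\hat G\subseteq\hat G\lambda(f)$ for all $f\in M_*$.
\end{lem}
\begin{pf}
(a) By Theorem \ref{closable} for $\hat W$, the functionals $f$ for which $p=\lambda(f)$ is self-adjoint span a dense subspace of $M_*$. For each such $f\neq0$, write $f=\omega_{\xi_0,\eta_0}$ in a normal representation in which both vectors are cyclic. Then
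$$\langle\hat\lambda(\bar\omega)\xi_0,\hat\lambda(\omega')^*\eta_0\rangle=(\omega'\ot\bar\omega)\hat\Delta(p)=\langle\hat\lambda(\bar\omega')^*\eta_0,\hat\lambda(\omega)\xi_0\rangle .$$
Hence $\hat\lambda(\omega)\xi_0\mapsto\hat\lambda(\bar\omega)\xi_0$ is well defined and closable, and its closure is an involution. By (\ref{absorb}),
$$u_{\eta,\xi}\hat\lambda(\omega)=\hat\lambda\big((\omega_{\xi,\eta}\ot\omega)(U^*(1\ot\,\cdot\,)U)\big),$$
which gives the commutation relation. The direct sum over all $f$ is faithful.
\sm
(b) Repeat the construction with $\lambda$ and $\hat\lambda$ interchanged.
\end{pf}

We suppress these representations from the notation. Write $G^*=IP^{1/2}$, where $P=GG^*$.

\begin{lem}\label{polar}
Let $U$ be an isometric corepresentation and put $U_f=(\id\ot f)U$. Let $F=J\nabla^{1/2}$ be an involution on $H_U$ with $U_{\bar f}F\subseteq FU_f$ for all $f\in M_*$. Then $U$ is unitary. On $H_U\ot K$ it commutes with $\nabla^{it}\ot P^{it}$, and $(J\ot I)U(J\ot I)=U^*$.
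\end{lem}
\begin{pf}
The hypothesis says that $u_{\eta,F\xi}=u_{F^*\eta,\xi}^*$ for $\xi\in D(F)$ and $\eta\in D(F^*)$. For $\alpha\in D(G^*)$ and $\beta\in D(G)$ we get
$$\langle u_{\eta,F\xi}G^*\alpha,\beta\rangle=\langle Gu_{F^*\eta,\xi}\beta,\alpha\rangle=\langle u_{\xi,F^*\eta}G\beta,\alpha\rangle .$$
Consider the involution $Z=F\ot G^*$, whose adjoint is $F^*\ot G$. The last equality extends to $\langle UZ\zeta,\zeta'\rangle=\langle Z^*\zeta',U^*\zeta\rangle$ for $\zeta\in D(Z)$ and $\zeta'\in D(Z^*)$. Thus $UZ\subseteq ZU^*$.

For $\zeta\in D(Z)$, it follows that $U\zeta=ZU^*Z\zeta\in D(Z)$ and
$$UU^*\zeta=ZU^*ZU^*\zeta=ZU^*UZ\zeta=\zeta.$$
So $U$ is unitary and $UZ=ZU^*$. Now use the uniqueness of the polar decomposition.
\end{pf}

Let $\theta=\Tr(P\,\cdot)$ on $\cL(K)$. Then $\theta=\sum_k\omega_{Ge_k}$ for any orthonormal basis $(e_k)$ of $K$ adapted to the spectral subspaces of $P$ for the intervals $[2^n,2^{n+1})$. For modular unitaries, part (c) below is in \cite{MRW1}.

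\begin{prop}\label{tau}
(a) The automorphisms $\tau_t={\rm Ad}\,P^{it}$ and the anti-automorphism $\kappa(x)=Ix^*I$ preserve $M$. They satisfy $\Delta\tau_t=(\tau_t\ot\tau_t)\Delta$ and $\Delta\kappa=\sigma(\kappa\ot\kappa)\Delta$. There is an involutive anti-automorphism $\hat\kappa$ of $\hat M$ with $(\hat\kappa\ot\kappa)W=W$.
\sm
(b) For $\eta\in D(G^*)$ and $x\in\cL(H)_+$,
$$(\id\ot\theta)\big(W^*(x\ot\eta\eta^*)W\big)=(\id\ot\omega_{G^*\eta})\big(W(x\ot1)W^*\big).$$
The same holds if $x$ has an additional leg on which $W$ does not act.
\sm
(c) If $y\in M$ and $\Delta(y)$ equals $1\ot y$ or $y\ot1$, then $y$ is a scalar. Moreover, $M\cap\hat M'=M'\cap\hat M=\CC$.
\end{prop}
\begin{pf}
(a) Apply Lemma \ref{polar} to $W$ acting on $\hat K\ot K$, with $F=\hat G$. The coefficients span a weakly dense subspace of $M$, and
$$\tau_t(u_{\eta,\xi})=u_{\nabla^{it}\eta,\nabla^{it}\xi},\qquad\kappa(u_{\eta,\xi})=u_{J\xi,J\eta}.$$
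The assertions follow, with $\hat\kappa(y)=Jy^*J$.
\sm
(b) Lemma \ref{inv}(a) for $U=W$ says that $\lambda(\omega_{G\beta,\eta})=\lambda(\omega_{\beta,G^*\eta})^*$ for $\beta\in D(G)$. So both sides equal $\sum_k\lambda(\omega_{e_k,G^*\eta})\,x\,\lambda(\omega_{e_k,G^*\eta})^*$.
\sm
(c) The solutions of $\Delta(y)=1\ot y$ form a $\tau$-invariant von Neumann algebra. A $\tau$-entire solution $y$ preserves $D(G^*)$ and satisfies $W^*(1\ot y)=(y\ot1)W^*$. Part (b) with $x=1$ gives $\|G^*y\eta\|^21=\|G^*\eta\|^2yy^*$. Applying this also to $y+1$ and $y+i$, we see that $y$ is a scalar. By density, all solutions are scalars. Using $\kappa$, the same is true of the solutions of $\Delta(y)=y\ot1$, which form $M\cap\hat M'$. Finally, pass to $\hat W$.
\end{pf}

Let $\top:\cL(H)\to\cL(\bar H)$ denote transposition.

\begin{lem}\label{V}
The pair $(K,G)$ can be chosen so that there is a unitary $V\in M\vt\cL(K)$ commuting with $P^{it}\ot P^{it}$ and satisfying
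$$\Delta(x)=V^*(1\ot x)V,\qquad(\Delta\ot\id)V=V_{13}V_{23}.$$
\end{lem}
\begin{pf}
Represent $M$ on $\bar H$ by $\top\circ\kappa$. By Proposition \ref{tau}(a), $V_0=(\kappa\ot\top)(W_{21})$ satisfies the two equations. Any two faithful normal representations have equivalent multiples. So after replacing $(K,G)$ by a multiple, we may take $V_0\in M\vt\cL(K)$.

Each $V_r={\rm Ad}(P^{ir}\ot P^{ir})(V_0)$ satisfies the same equations. Let $P_0^{it}$ be translation by $t$ on $L^2(\RR)$, and let $I_0$ be complex conjugation. Replace $(K,G)$ by $(L^2(\RR)\ot K,\,P_0^{1/2}I_0\ot G)$, with $M$ acting on the second factor. This preserves Lemma \ref{inv}(a), $\tau$ and $\kappa$. Now let $V$ be multiplication by the function $r\mapsto V_r$.
\end{pf}

Recall from \cite{KV2} that $\GG=(M,\Delta)$ is a \emph{locally compact quantum group} if it has a left and a right invariant normal semifinite faithful weight. We write $\WW$ for its right regular representation, and put $C_0(\GG)=S_\WW$ and $C_0(\hat\GG)=\hat S_\WW$, with the comultiplications of Section 1.

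\begin{thm}\label{haar}
Let $W$ be any well-behaved multiplicative unitary. Then $\GG=(M,\Delta)$ is a locally compact quantum group and $S_W=C_0(\GG)$. Moreover, there is an isomorphism of $\hat M$ onto $C_0(\hat\GG)''$ which carries $W$ to $\WW$ and $\hat S_W$ to $C_0(\hat\GG)$.
\end{thm}
\begin{pf}
Let ${\cal M}=M\vt\cL(K)$ act on $H\ot K$, with the coaction $\epsilon(x)=W_{13}(x\ot1)W_{13}^*$. Fix a unit vector $\xi\in H$ and define a non-zero normal weight on $\cal M$ by
$$\Theta(x)=(\omega_\xi\ot\theta)(W^*V^*xVW).$$
By Proposition \ref{tau}(b), $\Theta(V(1\ot p)V^*)<\infty$ for every finite rank projection $p$ with range in $D(G^*)$. Hence $\Theta$ is semifinite.

We first show that $\Theta$ is invariant. Lemma \ref{V} gives, on $H\ot K\ot K$,
$$D:=W_{12}V_{13}W_{13}=V_{13}V_{23}W_{12}W_{13}=V_{13}W_{13}V_{23}.$$
It also shows that $\theta\ot\theta$ is invariant under ${\rm Ad}\,V$. So for $x\ge0$ and $\eta\in D(G^*)$, Proposition \ref{tau}(b) yields
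$$\Theta\big((\id\ot\omega_{G^*\eta})\epsilon(x)\big)=(\omega_\xi\ot\theta\ot\theta)\big(D^*x_{13}(\eta\eta^*)_2D\big)=\Theta(x)\|G^*\eta\|^2.$$
Suppose $\Theta(x)<\infty$. The lower semicontinuous quadratic form $\gamma\mapsto\Theta((\id\ot\omega_\gamma)\epsilon(x))$ equals $\Theta(x)\|\gamma\|^2$ on a dense subspace. It is therefore bounded, and the equality holds everywhere. Thus $\Theta((\id\ot f)\epsilon(x))=f(1)\Theta(x)$ for all $f\in M_*^+$.

Let $1-q$ be the support of $\Theta$. Invariance gives $\epsilon(q)\le q\ot1$. So the range of $q$ is invariant under the $C^*$-algebra $\hat B\ot1$, and $q$ commutes with this algebra. By Proposition \ref{tau}(c), $q\in1\ot\cL(K)$. Cutting down by $1-q$, we may assume that ${\cal M}=M\vt\cL(K_0)$ and that $\Theta$ is faithful.

Let $\Lambda_\Theta$ be the GNS map of $\Theta$. By invariance, the usual formula
$$U(\Lambda_\Theta(x)\ot\gamma)=\sum_k\Lambda_\Theta\big((\id\ot\omega_{\gamma,e_k})\epsilon(x)\big)\ot e_k$$
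defines an isometry with $U_f\Lambda_\Theta(x)=\Lambda_\Theta((\id\ot f)\epsilon(x))$ and $U(x\ot1)=\epsilon(x)U$. The first relation shows that $U$ is an isometric corepresentation, and that Lemma \ref{polar} applies with $F$ the Tomita operator of $\Theta$. Hence the modular group satisfies
$$\epsilon\circ\sigma^\Theta_t=(\sigma^\Theta_t\ot\tau_t)\circ\epsilon.$$
In particular, it preserves the fixed point algebra $1\ot\cL(K_0)$. There it is implemented by a one-parameter unitary group. Let $p$ be a rank one projection under a bounded spectral projection of the generator. Then $1\ot p$ is $\sigma^\Theta$-entire, so $(1\ot p)\mathfrak n_\Theta(1\ot p)\subseteq\mathfrak n_\Theta$. It follows that
$$\psi(x)=\Theta(x\ot p)$$
is semifinite on $M$. It is also normal, faithful and right invariant, and $\psi\circ\kappa$ is left invariant. So $\GG$ is a locally compact quantum group.

It remains to compare $W$ with $\WW$, which is constructed from $\psi$ as $U$ was from $\Theta$. We follow \cite[Section 3]{SW2}. For unitary corepresentations put $U\times U'=U_{13}U'_{23}$ and $U^c=(\top\ot\kappa)U$. Then $(U\times U')^c\cong U'^c\times U^c$, and $\WW^c\cong\WW$ by Lemma \ref{polar}. By (\ref{absorb}), $\WW\times W$ is equivalent to a multiple of $W$. By (\ref{absorb}) for $\WW$, the same corepresentation $\WW\times W\cong(W^c\times\WW)^c$ is equivalent to a multiple of $\WW$. So $W$ and $\WW$ are quasi-equivalent, and the remaining assertions follow by slicing.
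\end{pf}

\begin{rem}
The proof uses the condition $W\in M(\hat S_W\ot S_W)$ through Lemma \ref{spans}. We do not know whether it follows from the self-adjointness of $S_W$ and $\hat S_W$. For Fourier dualities it always holds, as we show next.
\end{rem}

\section{Fourier dualities with a covariant representation}

In this section, $(T,X,S)$ is a Fourier duality with a covariant representation $(\mu,\nu)$ on $H$. Let $W=(\nu\ot\mu)X$, which is a multiplicative unitary, and let $N_\mu=\mu^*(\cL(H)_*)$. Part (a) below is also a consequence of \cite[4.5 and 4.6]{Ng}.

\begin{lem}\label{legs}
(a) $N_\mu$ is a right Hopf ideal contained in every left Hopf ideal of $S^*$.
\sm
(b) For any Fourier duality $(T',X',S)$, the space $j_{T'}(N_\mu)$ is a dense subspace of $T'$.
\sm
(c) $W$ is well-behaved, with $S_W=\mu(S)$ and $\hat S_W=\nu(T)$.
\end{lem}
\begin{pf}
(a) Let $N\ne0$ be a closed $S$-invariant subspace of $S^*$. The closed span of $\cL(H)_*\ot N$ in $(\cK\ot S)^*$ is invariant under $M(\cK\ot S)$, hence under conjugation by $v$. By (\ref{cov}), $[N_\mu N]=N_\mu$. This gives both assertions.
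\sm
(b) By (a), $N_\mu\subseteq j_{T'}^{-1}(T')$, and $[j_{T'}(N_\mu)]$ is a right ideal of $T'$. Since $(\id\ot\mu)X'$ is a unitary multiplier of $T'\ot\cK$, we have $[j_{T'}(N_\mu)T']=T'$.
\sm
(c) This follows from (b) and symmetry.
\end{pf}

We may now use the notation and results of Section 3. In particular $B=\mu(S)$ and $M_*=N_\mu$. The next argument is modelled on \cite{MRW1}.

\begin{lem}\label{corep}
For any $C^*$-algebra $D$, the map $\id\ot\mu$ is a bijection from the unitary corepresentations in $M(D\ot S)$ onto those in $M(D\ot B)$.
\end{lem}
\begin{pf}
By (\ref{cov}) there is a $*$-homomorphism $\Delta_S:B\to M(B\ot S)$ with $\Delta_S\mu=(\mu\ot\id)\delta_S$. If $\tilde U$ is a corepresentation and $U=(\id\ot\mu)\tilde U$, then $(\id\ot\Delta_S)U=U_{12}\tilde U_{13}$. This proves injectivity.

Given $U$, put $Z=U_{12}^*(\id\ot\Delta_S)U$. From $(\Delta\ot\id)\Delta_S=(\id\ot\Delta_S)\Delta$ we get $(\id\ot\Delta\ot\id)Z=Z_{134}$. By Proposition \ref{tau}(c), $Z=\tilde U_{13}$ for a unitary $\tilde U\in M(D\ot S)$. Clearly $(\id\ot\mu)\tilde U=U$. The relation $(\id\ot\delta_S)\Delta_S=(\Delta_S\ot\id)\Delta_S$ shows that $\tilde U$ is a corepresentation.
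\end{pf}

By \cite{Kus}, there are a Hopf $C^*$-algebra $C_0^u(\hat\GG)$ and a bicharacter $\WW^u\in M(C_0^u(\hat\GG)\ot B)$ with two properties. Its slices by $M_*$ form a dense subspace of $C_0^u(\hat\GG)$. Every unitary corepresentation of $B$ is $(\varphi\ot\id)\WW^u$ for a unique non-degenerate $*$-homomorphism $\varphi$. In \cite[2.2 and 2.7]{Ng}, $S$ is called \emph{symmetrically dualizable} when it has such a universal corepresentation (the \emph{strong dual}) and this defines a Fourier duality.

\begin{thm}\label{main}
Let $(T,X,S)$ be a Fourier duality with a covariant representation $(\mu,\nu)$ on $H$.
\sm
(a) There is an $X^\sigma$-covariant representation.
\sm
(b) $A_S=\mu^*(\cL(H)_*)$, and this is both the smallest left and the smallest right Hopf ideal of $S^*$. The same holds for $T$ and $\nu$.
\sm
(c) There is a locally compact quantum group $\GG$ such that $\nu$ and $\mu$ induce isomorphisms $T_{irr}\cong C_0(\hat\GG)$ and $S_{irr}\cong C_0(\GG)$, carrying the image of $X$ to $\WW$.
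\sm
(d) $S$ and $T$ are symmetrically dualizable. The strong dual of $S$ is $C_0^u(\hat\GG)$.
\end{thm}
\begin{pf}
(a) As in \cite{MRW2}, put $\mu'=\top\kappa\mu$ and $\nu'=\top\hat\kappa\nu$. With $u'=(\id\ot\mu')X$ and $v'=(\nu'\ot\id)X$, the pair $(\nu',\mu')$ is $X^\sigma$-covariant exactly when
$$v'_{23}X_{13}u'_{12}=u'_{12}v'_{23}.$$
Written as $v'_{23}X_{13}=u'_{12}v'_{23}u'^*_{12}$, this is an equality of corepresentations of $S$. By Lemma \ref{corep}, it is enough to check it after applying $\mu$ to the third leg. Writing it as $X_{13}u'_{12}=v'^*_{23}u'_{12}v'_{23}$ and using symmetry, we may likewise apply $\nu$ to the first leg. The resulting equation is the image of the pentagon equation under $\hat\kappa\ot\top\ot\kappa$.
\sm
(b) We have $N_{\mu'}=N_\mu$. Apply the symmetric form of Lemma \ref{legs}(a) to $(S,X^\sigma,T)$. It shows that $N_\mu$ is also a left Hopf ideal contained in every right Hopf ideal.
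\sm
(c) By (b), $S_{irr}\cong\mu(S)$ and $T_{irr}\cong\nu(T)$. Now use Lemma \ref{legs}(c) and Theorem \ref{haar}.
\sm
(d) Let $V_S\in M(C_0^u(\hat\GG)\ot S)$ correspond to $\WW^u$ under Lemma \ref{corep}. By the injectivity in that lemma, $V_S$ is universal and is a bicharacter. Its slices by $A_S$ are dense in $C_0^u(\hat\GG)$. Its slices on the other side include those of $X$, so that it defines a Fourier duality. The statement for $T$ follows from this and (a).
\end{pf}

A Fourier duality is a \emph{Kac-Fourier duality} (\cite[4.11]{Ng}) if $S$ and $T$ are irreducible and both $X$ and $X^\sigma$ have covariant representations. Theorem \ref{main} identifies these at once.

\begin{cor}
For a Fourier duality, the following are equivalent.
\sm
(1) It has a covariant representation $(\mu,\nu)$ with $\mu$ and $\nu$ injective.
\sm
(2) It is a Kac-Fourier duality.
\sm
(3) It is isomorphic to $(C_0(\hat\GG),\WW,C_0(\GG))$ for a locally compact quantum group $\GG$.
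\end{cor}

\section{Uniqueness of the reduced dual}

We finish by comparing $(T,X,S)$ with a second duality about which nothing is assumed. This needs some standard facts on $\GG$ from \cite{KV1}, \cite{KV2} and \cite{Kus}.

Let $\varphi$ be the left Haar weight, $J$ its modular conjugation, and $\varrho$ the modular element. Let $W_\ell$ be the left regular representation and $\hat B_\ell=[(f\ot\id)W_\ell:f\in M_*]$. The GNS map of $\psi$ is $\Lambda(x)=\Lambda_\varphi(x\varrho^{1/2})$ on a core. The dual modular data $\hat\nabla$ and $\hat J$ implement the polar decomposition of the antipode. Moreover, $\hat\nabla$ commutes strongly with $\varrho$, and $\hat J$ inverts both.

Let $\cal I$ be the span of the functionals $\omega_{\xi,\eta}$ with $\xi$ and $\eta$ in bounded joint spectral subspaces of $\log\varrho$ and $\log\hat\nabla$. It is dense in $M_*$. It is stable under the usual antilinear involution $f\mapsto f^\sharp$, which satisfies $U_{f^\sharp}=U_f^*$ for every unitary corepresentation $U$. Since $\Delta(\varrho)=\varrho\ot\varrho$, for $f=\omega_{\xi,\eta}\in\cal I$ and $x\in\mathfrak n_\psi$ we have $L_f(x)\in\mathfrak n_\psi$ and
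\begin{equation}\label{left}
\Lambda(L_f(x))=\ell(f)\Lambda(x),\qquad\ell(f)=(\omega_{\varrho^{-1/2}\xi,\eta}\ot\id)(W_\ell^*)\in\hat B_\ell.
\end{equation}
Finally, when $W=\WW$, conjugation by $J$ preserves $\hat B$ and $\hat B_\ell$, and $C=[JBJ\,\hat B_\ell]$ (see \cite[Section 2]{BSV}). Conjugating the equality $[C\hat B]=\cK$ by $J$, we obtain
\begin{equation}\label{three}
[B\hat B_\ell\hat B]=\cK.
\end{equation}

\begin{lem}\label{L2}
(a) The maps $x\mapsto bL_fR_g(x)$ on $B$, with $b\in B$ and $f,g\in M_*$, have the same closed span as the maps $x\mapsto f(x)b$.
\sm
(b) Let $\Phi$ be a finite sum of such maps with $f\in\cal I$. Then every eigenvector of $\Phi$ with non-zero eigenvalue lies in $\mathfrak n_\psi$.
\end{lem}
\begin{pf}
We may take $W=\WW$.
\sm
(a) Let $B$ act on itself by left multiplication. Let $\sf L$, $\sf R$ and $\sf F$ be the sets of maps $L_f$, $R_g$ and $x\mapsto w_{\xi,x^*\eta}^*$. Lemma \ref{spans}(b) gives $[B{\sf R}]=[{\sf R}B]$. The equality $(H^*\ot B)W=H^*\ot B$ gives $[B{\sf L}]=[B{\sf F}]$. Therefore
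$$[B{\sf LR}]=[B{\sf RL}]=[B{\sf RF}]=[\,x\mapsto(w_{\xi,yx^*\eta}\,w_{\eta',\xi'})^*\,],$$
where $y$ runs through $\hat B$. By (\ref{absorb}), the maps $\zeta\mapsto w_{\xi,\zeta}w_{\eta',\xi'}$ have the same closed span as the maps $\zeta\mapsto w_{\gamma,c\zeta}$ with $c\in C$. Since $[C\hat B]=\cK$, we obtain the closed span of the maps $x\mapsto w^*_{\gamma,kx^*\eta}$ with $k\in\cK$. For $k=\alpha\beta^*$ this map is $x\mapsto\omega_{\beta,\eta}(x)w_{\gamma,\alpha}^*$.
\sm
(b) The space $B\cap\mathfrak n_\psi$ is dense in $B$ and is complete in the norm $\|x\|+\|\Lambda(x)\|$. By (\ref{left}), $\Lambda(bL_fR_g(x))=b\,\ell(f)\lambda(g)\Lambda(x)$. So $\Phi$ is compact on this space, by (a) and (\ref{three}). Apply Lemma \ref{riesz}.
\end{pf}

\begin{thm}\label{unique}
Let $(T,X,S)$ be a Fourier duality with a covariant representation, and let $(T',X',S)$ be any Fourier duality. Then $(T',X',S)$ has a covariant representation. Moreover, there is a Hopf $*$-isomorphism $T'_{irr}\cong T_{irr}$ which identifies the images of $X'$ and $X$ in $M(T_{irr}\ot S)$.
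\end{thm}
\begin{pf}
Let $(\mu,\nu)$ be $X$-covariant. Put $U=(\id\ot\mu)X'$ and $j(g)=(g\ot\id)U$. By Lemma \ref{legs}(b), the slices $U_f$ with $f\in M_*$ form a dense subspace of $T'$. We first show that $j(T'^*)\cap B_0\ne0$.

Let $\cal C$ be the norm closure of $\{j(g):0\le g\in T'^\#\}$. It is a cone in $B$, it is closed under products, and its linear span is dense. For $f\in\cal I$ we have $L_fR_{f^\sharp}(j(g))=j(g(U_f\,\cdot\,U_f^*))$. Hence the compact operators
$$\Phi_{b,f}(x)=bL_fR_{f^\sharp}(x)\qquad(b\in{\cal C},\ f\in{\cal I})$$
preserve $\cal C$. The functionals $\chi_f=(f\ot f^\sharp)\Delta$ are non-negative on $\cal C$. By polarization they separate the points of $B$, so that ${\cal C}\cap-{\cal C}=0$.

By polarization and Lemma \ref{L2}(a), the closed span of the $\Phi_{b,f}$ contains a rank one idempotent. So some finite sum $\Phi'=\sum t_i\Phi_{b_i,f_i}$ with $|t_i|\le1$ has a non-zero eigenvalue. Let $\Phi=\sum\Phi_{b_i,f_i}$, and let $r$ be its spectral radius on the real Banach space $\overline{{\cal C}-{\cal C}}$. For $x\in\cal C$ we have
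$$|\chi_f(\Phi'^nx)|\le\chi_f(\Phi^nx).$$
If $r=0$, then all the functions $\chi_f((t-\Phi')^{-1}x)$ extend holomorphically to $t\neq0$. The Riesz projections of $\Phi'$ at non-zero points then vanish, a contradiction. So $r>0$.

The Krein-Rutman theorem \cite{KR} states that a compact operator which preserves a total closed cone and has spectral radius $r>0$ has an eigenvector for $r$ in that cone. Together with Lemma \ref{L2}(b), it provides a non-zero $x\in{\cal C}\cap\mathfrak n_\psi$.

Write $x=\lim j(g_n)$ with $g_n\ge0$. Choose $f\in\cal I$ with $x'=L_fR_{f^\sharp}(x)\ne0$; note that $x'\in\mathfrak n_\psi$. The functionals $g_n(U_f\,\cdot\,U_f^*)$ have norms $\chi_f(j(g_n))$, which are bounded. Any weak-* cluster point $g$ of them satisfies $j(g)=x'$. The functionals $h\in M_*$ which have the form $\langle\Lambda(\cdot),\eta\rangle$ on $\mathfrak n_\psi$ are dense, so $L_h(x')\ne0$ for one of them. Then
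$$j(g(U_h\,\cdot\,))=L_h(x')=(\omega_{\Lambda(x'),\eta}\ot\id)\WW$$
is a non-zero element of $j(T'^*)\cap B_0$.

Both $T'$ and $\hat B$ are quotients of $C_0^u(\hat\GG)$. Thus $T'^*$ and $\hat M_*$ are closed invariant subspaces of $C_0^u(\hat\GG)^*$. By the above, their intersection is $z\hat M_*$ for a non-zero central projection $z\in\hat M$. Let $g$ be a state of $T'$ and let $\xi\in zH$. By (\ref{absorb}), the product of $g$ and $\omega_\xi$ is $(g\ot\omega_\xi)(U^*(1\ot\,\cdot\,)U)$. It lies in $\hat M_*$ and in the algebra $T'^*$, so it vanishes at $1-z$. Hence $(1\ot(1-z))U(1\ot z)=0$, and so $(1-z)Bz=0$. By Proposition \ref{tau}(c), $z=1$.

Therefore the quotient map onto $\hat B$ factors through $T'$. This gives a surjection $\nu':T'\to\hat B$ with $(\nu'\ot\id)U=W$. By Lemma \ref{corep}, $(\nu'\ot\id)X'=(\nu\ot\id)X$. By (\ref{cov}), $(\mu,\nu')$ is $X'$-covariant. Theorem \ref{main} now gives $T'_{irr}\cong\hat B\cong T_{irr}$.
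\end{pf}

\begin{cor}
(a) Let $(T,X,S)$ and $(S,Y,R)$ be Fourier dualities, at least one of which has a covariant representation. Then both do, and there is an isomorphism $R_{irr}\cong T_{irr}$ which identifies the images of $Y$ and $X^\sigma$.
\sm
(b) Let $V$ and $W$ be well-behaved multiplicative unitaries. For every Hopf $*$-isomorphism $S_V\cong S_W$ there is a Hopf $*$-isomorphism $\hat S_V\cong\hat S_W$ such that together they carry $V$ to $W$.
\end{cor}
\begin{pf}
For (a), apply Theorems \ref{main}(a) and \ref{unique} to $(T,X,S)$ and $(R,Y^\sigma,S)$. For (b), apply Theorem \ref{unique} to $(\hat S_V,V,S_V)$ and $(\hat S_W,W,S_W)$, whose algebras are irreducible by Theorem \ref{main}(b).
\end{pf}

The covariant representation cannot be dispensed with, even for reduced dualities between irreducible Hopf $C^*$-algebras.

\begin{eg}\label{cones}\rm
Let $\Gamma=\RR^3\rtimes\RR_{>0}$, with product $(b,a)(b',a')=(b+ab',aa')$. Let $\Omega$ and $\Omega'$ be closed convex cones in $\RR^3$ which have non-empty interior and contain no line. Then $\Gamma_+=\Omega\times\RR_{>0}$ is a closed subsemigroup, so $S=C_0(\Gamma_+)$ is a Hopf $C^*$-algebra. The representations of $\Gamma$ whose restriction to $\RR^3$ has spectrum in $\Omega'$ are closed under tensor products. So $T=C_0(\Omega')\rtimes\RR_{>0}$ is a Hopf quotient of $C^*(\Gamma)$. Let $X$ be the image of the canonical bicharacter.

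A finite measure on one cone whose Fourier transform vanishes on the other is zero. Indeed, the transform is the boundary value of a holomorphic function on a tube, and it vanishes on an open set. Hence the transforms of $L^1(\Omega)$ are dense in $C_0(\Omega')$, and vice versa. It follows that $j_T(L^1(\Gamma_+))$ is dense in $T$.

Let $\pi$ be induced from the representation of $\RR^3$ on $L^2(\Omega')$ by multiplication with characters. It is contained in the regular representation, and it is faithful on $T$ by amenability. Let $A_\pi\subseteq T^*$ be its space of normal functionals. The closure of $j_S(A_\pi)$ is a $C_0(\RR_{>0})$-submodule of $C_0(\RR_{>0},C_0(\Omega))$ with dense fibres, so it equals $S$. Thus $(T,X,S)$ is a Fourier duality.

We claim that $A_S=L^1(\Gamma_+)$. This space is a Hopf ideal, and every Hopf ideal contains a non-zero positive $f\in L^1(\Gamma_+)$. The interior $O$ of $\Gamma_+$ satisfies $OsO=O$ for each $s\in\Gamma_+$, as one sees by taking the dilation in the first factor small. So $g*f*g>0$ almost everywhere on $\Gamma_+$ for strictly positive $g\in L^1(\Gamma_+)$, and the claim follows.

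Next, $A_T=A_\pi$. Let $\pi'$ be a cyclic representation of $T$. The spectral measure class of $L^2(\Omega')\ot\pi'|_{\RR^3}$ is absolutely continuous and dilation invariant. It dominates Lebesgue measure on a translate of $\Omega'$. So it is the Lebesgue class of $\Omega'$. Inducing, we find that $\pi\ot\pi'$ is quasi-equivalent to $\pi$. Hence $A_\pi$ is the smallest Hopf ideal. Thus the duality is reduced, and $S$ and $T$ are irreducible.

Now fix $\Omega$, and let $\Omega'$ be the cone over a convex $n$-gon. The infinite dimensional irreducible representations $\pi_r$ of $T$ are indexed by the rays $r\subseteq\Omega'$. The product $\pi_r\ot\pi_{r'}$ weakly contains $\pi_{r''}$ exactly when $r''\subseteq r+r'$. So the Hopf $C^*$-algebra $T$ determines the number $n$ of extreme rays. Therefore $S$ has infinitely many non-isomorphic reduced duals. By Theorem \ref{unique}, none of these dualities has a covariant representation.
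\end{eg}

\begin{thebibliography}{99}
\bibitem{BS} S. Baaj and G. Skandalis, Unitaires multiplicatifs et dualit\'e pour les produits crois\'es de $C^*$-alg\`ebres, Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 425--488.
\bibitem{BSV} S. Baaj, G. Skandalis and S. Vaes, Non-semi-regular quantum groups coming from number theory, Comm. Math. Phys. 235 (2003), 139--167.
\bibitem{DJM} K. De Commer, G. Janssens and W. Malfait, Haar measure for totally positive split real semisimple quantum groups of classical type, arXiv:2610.13213.
\bibitem{KR} M. G. Krein and M. A. Rutman, Linear operators leaving invariant a cone in a Banach space, Uspekhi Mat. Nauk 3 (1948), 3--95.
\bibitem{Kus} J. Kustermans, Locally compact quantum groups in the universal setting, Internat. J. Math. 12 (2001), 289--338.
\bibitem{KV1} J. Kustermans and S. Vaes, Locally compact quantum groups, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 837--934.
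\bibitem{KV2} J. Kustermans and S. Vaes, Locally compact quantum groups in the von Neumann algebraic setting, Math. Scand. 92 (2003), 68--92.
\bibitem{MV} A. Maes and A. Van Daele, The multiplicative unitary as a basis for duality, arXiv:math/0205284.
\bibitem{MRW1} R. Meyer, S. Roy and S. L. Woronowicz, Homomorphisms of quantum groups, M\"unster J. Math. 5 (2012), 1--24.
\bibitem{MRW2} R. Meyer, S. Roy and S. L. Woronowicz, Quantum group-twisted tensor products of $C^*$-algebras, arXiv:1305.0635.
\bibitem{Ng} C.-K. Ng, Duality of Hopf $C^*$-algebras, arXiv:math/0206009.
\bibitem{Roy} S. Roy, The Drinfeld double for $C^*$-algebraic quantum groups, arXiv:1404.5384.
\bibitem{SW1} P. M. So{\l}tan and S. L. Woronowicz, A remark on manageable multiplicative unitaries, Lett. Math. Phys. 57 (2001), 239--252.
\bibitem{SW2} P. M. So{\l}tan and S. L. Woronowicz, From multiplicative unitaries to quantum groups II, J. Funct. Anal. 252 (2007), 42--67.
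\bibitem{Tim} T. Timmermann, An invitation to quantum groups and duality, European Mathematical Society, 2008.
\bibitem{W1} S. L. Woronowicz, From multiplicative unitaries to quantum groups, Internat. J. Math. 7 (1996), 127--149.
\bibitem{W2} S. L. Woronowicz, Haar weight on some quantum groups, in: Group 24: Physical and mathematical aspects of symmetries, Institute of Physics, 2003.
\end{thebibliography}

\end{document}
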